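\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Invariant regions and viscosity independent $L^\infty$ bounds for the one-dimensional viscous shallow water system with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the height and the velocity of a one-dimensional viscous shallow water flow are bounded pointwise, uniformly in time and in the viscosity. The data may be arbitrarily large, need not decay at infinity, and may be arbitrarily close to a dry state. The classical invariant regions of the inviscid system are not preserved by the physical viscosity, which moreover degenerates with the height. We replace them by regions defined through a first order differential inequality for an auxiliary wave speed, and we show that these are exactly invariant. As a first consequence, the vanishing viscosity limit produces bounded solutions of the Saint-Venant system for all bounded data, and these solutions obey the sharp bounds on the Riemann invariants. As a second consequence, at fixed viscosity we construct flows on a dry bed whose width grows exactly linearly in time.
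\end{abstract}

\section{Introduction}
This paper is devoted to the viscous shallow water system on the real line:
\begin{equation}
\begin{cases}
\p_t h+\p_x(hu)=0,\\
\p_t(hu)+\p_x\big(hu^2+\frac12h^2\big)=\nu\,\p_x(h\,\p_xu),\\
(h,u)|_{t=0}=(h_0,u_0).
\end{cases}
\label{SW}
\end{equation}
The unknowns are the height $h\ge0$ and the velocity $u$. The viscosity $\nu$ is a positive constant and gravity is normalized to $1$. Gerbeau and Perthame \cite{GP} obtained this viscous term from the free surface Navier--Stokes equations. One may also view (\ref{SW}) as the compressible Navier--Stokes system with pressure $\rho^2/2$ and degenerate viscosity $\nu\rho$.

We shall use the effective velocity $v=u+\nu\p_x\ln h$, which goes back to Kanel' \cite{Kanel} and to Bresch and Desjardins \cite{BD}. It solves the damped transport equation
\begin{equation}
\p_tv+u\,\p_xv=-\p_xh=\frac h\nu\,(u-v),
\label{eqv}
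\end{equation}
which Haspot \cite{H1,H2} has used to estimate $v$ in $L^\infty$. The local forms of the energy balance and of the Bresch--Desjardins (BD) entropy balance are
\begin{align}
&\p_t\big(\tfrac12hu^2+\tfrac12h^2\big)+\p_x\big(\tfrac12hu^3+h^2u\big)=\nu\,\p_x(hu\,\p_xu)-\nu h(\p_xu)^2,\label{energy}\\
&\p_t\big(\tfrac12hv^2+\tfrac12h^2\big)+\p_x\big(\tfrac12huv^2+h^2u\big)=-\nu(\p_xh)^2.\label{BDent}
\end{align}

For $\nu=0$ one finds the Saint-Venant system
\begin{equation}
\p_th+\p_x(hu)=0,\qquad \p_t(hu)+\p_x\big(hu^2+\tfrac12h^2\big)=0,
\label{SV}
\end{equation}
whose Riemann invariants are $u\pm2\sqrt h$. Its large data theory in $L^\infty$ rests on two facts. The first is that the regions
\begin{equation}
\Sigma(a,b)=\big\{(h,u):\ a\le u-2\sqrt h,\ \ u+2\sqrt h\le b\big\}
\label{Sigma}
\end{equation}
are invariant when the same artificial diffusion is added to both equations (Chueh, Conley and Smoller \cite{CCS}). The second is compensated compactness, introduced in gas dynamics by DiPerna \cite{DP}. For $\psi\in C^2(\R)$, the weak entropy pairs of (\ref{SV}) are
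$$
\big(\eta^\psi,q^\psi\big)=h\int_{-1}^1\big(1,\ u+s\sqrt h\big)\,\psi(u+2s\sqrt h)\sqrt{1-s^2}\,ds .
$$
\begin{theorem}[Lions--Perthame--Souganidis \cite{LPS}]
Let $(h^n,u^n)$ be bounded in $L^\infty((0,\infty)\times\R)$, with $h^n\ge0$. Assume that for each $\psi\in C^2(\R)$ the sequence $\p_t\eta^\psi(h^n,u^n)+\p_xq^\psi(h^n,u^n)$ is relatively compact in $H^{-1}_{loc}$. Then a subsequence of $(h^n,h^nu^n)$ converges almost everywhere.
\label{thLPS}
\end{theorem}

The first fact is false for the physical viscosity. Indeed, (\ref{SW}) gives
$$
\big(\p_t+(u+\sqrt h)\p_x\big)(u+2\sqrt h)=\frac\nu h\,\p_x(h\,\p_xu).
$$
If $h_0$ is positive, periodic and not constant, and $u_0=b-2\sqrt{h_0}$, then the right hand side is positive somewhere at $t=0$. The solution therefore leaves $\Sigma(a,b)$ at once. This raises the question that we answer here: \emph{do the solutions of (\ref{SW}) nevertheless satisfy a pointwise bound that is independent of $\nu$?} Dilations of $(t,x)$ change $\nu$, so this is also the question of a time independent bound for data that do not decay at infinity.

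For fixed $\nu$, large global solutions with positive height were constructed by Haspot \cite{H1}; see also Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP} and Kang and Vasseur \cite{KV}. In this theory the height is bounded through the total energy and the total BD entropy, which yields a bound of order $\nu^{-2/3}$. The absence of invariant regions led Chen and Perepelitsa to treat the inviscid limit in a finite energy framework, first for a constant viscosity \cite{CP1} and then for (\ref{SW}) \cite{CP2}. That method does not show that the limits are bounded. Relative entropy methods give the inviscid limit near small $BV$ solutions \cite{CKV} and near a single shock \cite{Shock}, again by integral estimates. To our knowledge, no pointwise bound uniform in $\nu$ was available for large solutions of (\ref{SW}).

We obtain such a bound by deforming the regions (\ref{Sigma}). Set
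\begin{equation}
Q(h,n,c)=h+n^2-5nc+5c^2=h+\big(n-\tfrac52c\big)^2-\tfrac54c^2 .
\label{defQ}
\end{equation}
With $n_+=\max(n,0)$, we have
\begin{equation}
Q(h,n,c)\ge h-\tfrac14n_+^2\quad\mbox{for all }c>0,\qquad\mbox{with equality if }c=\tfrac n2 .
\label{infQ}
\end{equation}
For $h>0$, the condition $u-2\sqrt h\ge a$ thus means that $Q(h,u-a,c)\le0$ for some $c>0$. We modify this description in two ways: we replace $u$ by $v$, and we add a term of order $\nu$ that contains the derivative of $c$. The function $c$ is then evolved by an ordinary differential equation along particle paths, chosen so that the inequality persists. The construction resembles a pseudopotential in the sense of Wahlquist and Estabrook \cite{WE}, with a sign condition in place of the compatibility condition.

The new regions control the BD entropy on every interval of mass of order $\nu$. To reach pointwise bounds we combine this with a one-sided estimate on the increments of $u$. That estimate is an integrated form of the maximum principle for the active potential $\nu h\p_xu-h^2/2$ of \cite{CDNP}.

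\section{Main results}
We call $(h_0,u_0)$ a \emph{smooth datum} if both functions are bounded together with all their derivatives and $\inf h_0>0$. A \emph{smooth solution} on $[0,T)$ is a solution with the same properties on $[0,T']\times\R$ for each $T'<T$. Periodic data and data with different limits at $\pm\infty$ are included. We write $v_0=u_0+\nu\p_x\ln h_0$.

\begin{theorem}
There is an absolute constant $C_0$ with the following property. Let $\nu>0$, let $(h_0,u_0)$ be a smooth datum, and let $M>0$ satisfy
\begin{equation}
h_0\le M^2,\qquad|u_0|\le M,\qquad\int_Ih_0v_0^2\,dx\le\nu M^3
\label{hyp}
\end{equation}
for every interval $I$ with $\int_Ih_0\,dx=\nu M$. Then (\ref{SW}) has a unique global smooth solution, and
\begin{equation}
\sqrt{h(t,x)}+|u(t,x)|\le C_0M\qquad\mbox{for all }t\ge0,\ x\in\R.
\label{main}
\end{equation}
Moreover $|v|\le\max(\|v_0\|_{L^\infty},C_0M)$, and at each time $\int_Ihv^2dx\le C_0\nu M^3$ for every interval $I$ with $\int_Ih\,dx=\nu M$.
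\label{thbound}
\end{theorem}

\begin{remark}
One may always take $M=\max(\|\sqrt{h_0}\|_{L^\infty},\|u_0\|_{L^\infty},\|v_0\|_{L^\infty})$. This allows $\ln h_0$ to vary by order one over the viscous length $\nu/M$, and it puts no restriction on the derivatives of $u_0$. The estimates do not depend on $\inf h_0$. We do not know whether the last condition in (\ref{hyp}) can be dropped.
\end{remark}

Our second result concerns the inviscid limit.

\begin{theorem}
For a sequence $\nu\to0$, let $(h^\nu,u^\nu)$ be the solutions of (\ref{SW}) with smooth data $(h_0^\nu,u_0^\nu)$. Assume that $h_0^\nu$, $u_0^\nu$, $v_0^\nu$ are uniformly bounded and that $(h_0^\nu,h_0^\nu u_0^\nu)\to(h_0,h_0u_0)$ almost everywhere. Then, along a subsequence, $(h^\nu,h^\nu u^\nu)\to(h,hu)$ almost everywhere and in $L^p_{loc}$ for all $p<\infty$. The limit $(h,u)$ belongs to $L^\infty((0,\infty)\times\R)$, it is a weak solution of (\ref{SV}) with datum $(h_0,u_0)$, and
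\begin{equation}
\p_t\big(\tfrac12hu^2+\tfrac12h^2\big)+\p_x\big(\tfrac12hu^3+h^2u\big)\le0 .
\label{enineq}
\end{equation}
Assume in addition that $(h_0^\nu,u_0^\nu)$ takes its values in $\Sigma(a-o(1),b+o(1))$ and that
\begin{equation}
\nu\,\|\p_x\ln h_0^\nu\|_{L^\infty}+\nu\,\|\p_xu_0^\nu/h_0^\nu\|_{L^\infty}\to0 .
\label{prep}
\end{equation}
Then $(h,u)\in\Sigma(a,b)$ almost everywhere on $\{h>0\}$.
\label{thlimit}
\end{theorem}

\begin{remark}
Every measurable datum with values in $\Sigma(a,b)$, dry regions included, has such an approximation. Mollify $u_0\pm2\sqrt{h_0}$ at the scale $\delta=\nu^{1/4}$ and add $\delta$ to the larger invariant. Then $h_0^\nu\ge\delta^2/16$, and the quantity in (\ref{prep}) is $O(\nu\delta^{-3})$. We claim neither uniqueness of the limit nor entropy inequalities other than (\ref{enineq}).
\end{remark}

We next fix $\nu$ and consider a finite mass of water on a dry bed. By a \emph{weak solution} we mean a pair of bounded functions $(h,u)$ with $h\ge0$ and $\p_x\sqrt h\in L^\infty_{loc}([0,\infty);L^2_{loc})$, such that
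\begin{equation}
\p_th+\p_x(hu)=0,\qquad\p_t(hv)+\p_x\big(u\,hv+\tfrac12h^2\big)=0,\qquad hv:=hu+\nu\p_xh,
\label{weak}
\end{equation}
in the sense of distributions, with the prescribed initial values. For smooth solutions this is equivalent to (\ref{SW}).

\begin{theorem}
Let $\nu>0$, $u_0\in L^\infty(\R)$ and $\sqrt{h_0}\in H^1(\R)$, with $h_0\not\equiv0$ supported in $[x_1,x_2]$. Then (\ref{SW}) has a global weak solution, and there are constants $A,\kappa,t_0>0$, such that
$$
\sqrt h+|u|\le A,\qquad{\rm supp}\,h(t)\subset[x_1-At,\,x_2+At]\quad(t\ge0),
$$
and ${\rm diam}\,{\rm supp}\,h(t)\ge\kappa t$ for $t\ge t_0$.
\label{thdry}
\end{theorem}

We finally describe the invariant regions, on which all these results depend. Let $\mathcal C$ be the set of functions $c\in C^1(\R)$ such that $c$ and $c'$ are bounded and $\inf c>0$. For a smooth datum $(h,u)$ with effective velocity $v$, we write
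\begin{align*}
(h,u)\in\mathcal R^-_\nu(a)&\quad\mbox{if}\quad\phantom{-}\tfrac\nu3\,\p_x(c^3)+h\,Q(h,v-a,c)\le0\quad\mbox{for some }c\in\mathcal C,\\
(h,u)\in\mathcal R^+_\nu(b)&\quad\mbox{if}\quad-\tfrac\nu3\,\p_x(c^3)+h\,Q(h,b-v,c)\le0\quad\mbox{for some }c\in\mathcal C .
\end{align*}
We call such a function $c$ \emph{admissible}.

\begin{theorem}
Let $(h,u)$ be a smooth solution of (\ref{SW}) on $[0,T)$. If $(h_0,u_0)\in\mathcal R^-_\nu(a)$, with admissible function $c_0$, then $(h,u)(t)\in\mathcal R^-_\nu(a)$ for all $t<T$. An admissible function $c(t)$ can be chosen so that
\begin{equation}
c(t)\le\max\Big(\sup c_0,\ \sup_{[0,t]\times\R}\big(|u-a|+\sqrt h\big)\Big).
\label{cbound}
\end{equation}
The same holds for $\mathcal R^+_\nu(b)$, with $b$ in place of $a$.
\label{thinv}
\end{theorem}

\begin{remark}
By (\ref{infQ}), when $\nu=0$ the two inequalities reduce to the two inequalities that define $\Sigma(a,b)$. The proof uses the exact form of the pressure and of the viscosity in (\ref{SW}). We do not treat other constitutive laws, friction or topography.
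\end{remark}

Theorem \ref{thinv} is proved in Section \ref{s3}. Sections \ref{s4}, \ref{s5} and \ref{s6} contain the proofs of Theorems \ref{thbound}, \ref{thlimit} and \ref{thdry}. An algebraic lemma is proved in the Appendix.

\section{Proof of Theorem \ref{thinv}}
\label{s3}
\subsection*{Lagrangian coordinates}
After a dilation of $(t,x)$ we may assume that $\nu=1$. The reflection $(x,u)\mapsto(-x,-u)$ preserves (\ref{SW}) and exchanges $\mathcal R^+_1(b)$ with $\mathcal R^-_1(-b)$. By Galilean invariance it then suffices to treat $\mathcal R_1^-(0)$.

Let $X(t)$ be the particle path starting at $0$, and let $y=\int_{X(t)}^xh(t,x')\,dx'$. This is a global change of variables, with $\p_y=h^{-1}\p_x$. In the variables $(t,y)$ the system reads
\begin{equation}
h_t=-h^2u_y,\qquad u_t=\big(h^2(u_y-\tfrac12)\big)_y,\qquad h_y=v-u,\qquad v_t=-h\,(v-u).
\label{Lag}
\end{equation}
The inequality that we have to propagate is
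$$
F:=c^2c_y+Q(h,v,c)\le0 .
$$

\subsection*{Evolution of the auxiliary speed $c$}
For each $y$ we define $c(\cdot,y)$ by the ordinary differential equation
\begin{equation}
c^2c_t=G(h,u,c):=h^2\Big(u-\frac52c\Big)+\frac43h^{5/2}-\frac56\,\frac{h^4}{c^3},\qquad c(0,y)=c_0(y).
\label{ode}
\end{equation}
Fix $T'<T$. The functions $h$ and $u$ are bounded with their derivatives on $[0,T']\times\R$. Hence (\ref{ode}) has a solution $c(t)\in\mathcal C$ for a short time. It can be continued up to $T'$ as long as $c$ stays in a fixed compact subset of $(0,\infty)$, because $c_y$ solves the linear equation obtained by differentiating (\ref{ode}). Since $G<0$ when $c\ge|u|+\sqrt h$, the upper bound (\ref{cbound}) holds on the interval of existence.

We compute $F_t$ on this interval. Put $d=v-u=h_y$. Since $(c^2c_y)_t=(c^2c_t)_y$, we have
$$
F_t=G_u\,u_y+G_h\,d+G_c\,c_y+h_t+(2v-5c)\,v_t+c^{-2}Q_c\,G .
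$$
We have $G_u=h^2$, so the terms $G_uu_y$ and $h_t$ cancel. Next,
$$
G_h=h(2u-5c)+\tfrac{10}3\big(h^{3/2}-h^3c^{-3}\big),\qquad v_t=-hd,\qquad c_y=c^{-2}(F-Q).
$$
It follows that
\begin{equation}
F_t=c^{-2}G_c\,F+K,
\label{eqF}
\end{equation}
where $K$ is the following function of $(h,u,v,c)$ alone:
\begin{equation}
K=-2hd^2+\tfrac{10}3\,d\,\big(h^{3/2}-h^3c^{-3}\big)+c^{-2}\big(Q_c\,G-G_c\,Q\big).
\label{defK}
\end{equation}

\begin{lemma}
We have $K\le0$ for all $h>0$, $c>0$ and $u,v\in\R$.
\label{lemK}
\end{lemma}

The proof is given in the Appendix. For each $y$, (\ref{eqF}) is a linear differential equation in $t$ with a nonpositive source and a nonpositive initial value. Therefore $F\le0$ as long as $c$ exists.

\subsection*{Lower bound for $c$}
Let $\underline h>0$ be the infimum of $h$ on $[0,T']\times\R$. By (\ref{defQ}), the inequality $F\le0$ gives
$$
\tfrac13(c^3)_y\le\tfrac54c^2-\underline h .
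$$
Suppose that the right hand side equals $-\delta<0$ at some point $(t,y_0)$. Then $c(t,\cdot)$ decreases on $[y_0,\infty)$, and $(c^3)_y\le-3\delta$ on this whole half line. This is impossible for a positive function. Thus $c^2\ge\frac45\underline h$.

Consequently $c$ stays in a compact subset of $(0,\infty)$ and exists on $[0,T']$. As $T'<T$ is arbitrary, Theorem \ref{thinv} is proved. \hfill$\Box$

\section{Proof of Theorem \ref{thbound}}
\label{s4}
The change of unknowns
$$
h=M^2\,\tilde h\Big(\frac{M^2t}\nu,\frac{Mx}\nu\Big),\qquad u=M\,\tilde u\Big(\frac{M^2t}\nu,\frac{Mx}\nu\Big)
$$
reduces the proof to the case $\nu=M=1$. The classical local theory in H\"older spaces (see \cite{Nash}) gives a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $1/h$ or some $C^k$ norm of $(h,u)$ is unbounded as $t\to T^*$.

We work on $[0,T^*)$ in the coordinates (\ref{Lag}). The letter $C$ denotes absolute constants. The assumption (\ref{hyp}) becomes
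\begin{equation}
h_0\le1,\qquad|u_0|\le1,\qquad\int_y^{y+1}v_0^2\le1\quad\mbox{for all }y\in\R.
\label{hypL}
\end{equation}

\subsection*{The datum lies in $\mathcal R_1^-(-6)\cap\mathcal R_1^+(6)$}
Define $c_0\in\mathcal C$ by
$$
c_0(y)^3=8+6\int_0^1(1-s)\,v_0(y+s)^2\,ds .
$$
Then $8\le c_0^3\le14$, so that $c_0\ge2$ and $|6-\frac52c_0|\le1$. An integration by parts gives
$$
c_0^2\,\p_yc_0=-2v_0^2+2\int_y^{y+1}v_0^2\le2-2v_0^2 .
$$
On the other hand, by (\ref{defQ}),
$$
Q(h_0,v_0+6,c_0)\le1+(2v_0^2+2)-5=2v_0^2-2 .
$$
Hence the datum belongs to $\mathcal R_1^-(-6)$. By reflection it also belongs to $\mathcal R_1^+(6)$.

\subsection*{Uniformly local estimate on $h$ and $v$}
Fix $t<T^*$. Theorem \ref{thinv} provides $c,\tilde c\in\mathcal C$ such that
$$
c^2c_y+Q(h,6+v,c)\le0,\qquad-\tilde c^{\,2}\tilde c_y+Q(h,6-v,\tilde c)\le0 .
$$
We add these inequalities and set $D=\frac13(c^3-\tilde c^{\,3})$. This gives
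$$
D_y+2h+2v^2+72-5v(c-\tilde c)-30(c+\tilde c)+5(c^2+\tilde c^{\,2})\le0 .
$$
Since $c$ and $\tilde c$ are positive, $(c-\tilde c)^2\le c^2+\tilde c^{\,2}$. Young's inequality then gives
$$
5|v|\,|c-\tilde c|\le\tfrac{25}{16}v^2+4(c^2+\tilde c^{\,2}),\qquad30(c+\tilde c)\le900+\tfrac12(c^2+\tilde c^{\,2}).
$$
We obtain
\begin{equation}
D_y+2h+\tfrac7{16}v^2+\tfrac12(c^2+\tilde c^{\,2})\le828 .
\label{eqD}
\end{equation}

We have $c^2+\tilde c^{\,2}\ge|3D|^{2/3}$, so there is an absolute constant $D_0$ such that $D_y\le-1$ wherever $|D|\ge D_0$. If $D>D_0$ at some point, then $D\to+\infty$ as $y\to-\infty$. If $D<-D_0$ at some point, then $D\to-\infty$ as $y\to+\infty$. Both are excluded because $D$ is bounded. Hence $|D|\le D_0$, and integration of (\ref{eqD}) yields
\begin{equation}
\int_y^{y+1}(h+v^2)(t,\xi)\,d\xi\le C\qquad\mbox{for all }t<T^*,\ y\in\R.
\label{uloc}
\end{equation}

\subsection*{One-sided estimate on the increments of $u$}
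By (\ref{Lag}), the function $w=u-y/2$ solves $w_t=(h^2w_y)_y$. On the half plane $\{y_1\le y_2\}$, set $W=w(t,y_2)-w(t,y_1)$. Then
$$
W_t=\sum_{i=1}^2\p_{y_i}\big(h^2(t,y_i)\,\p_{y_i}W\big).
$$
On $[0,T']$, with $T'<T^*$, the coefficients and their derivatives are bounded, and $W$ is bounded from above. Moreover $W=0$ on $\{y_1=y_2\}$, and $W\le2$ at $t=0$ by (\ref{hypL}).

We apply the maximum principle to $W-\e e^{\Lambda t}(1+y_1^2+y_2^2)$ with $\Lambda$ large, and let $\e\to0$. We get $W\le2$, that is,
\begin{equation}
u(t,y+s)-u(t,y)\le2+\frac s2\qquad\mbox{for all }s\ge0 .
\label{oneside}
\end{equation}

\subsection*{$L^\infty$ estimates on $h$, $u$ and $v$}
We omit the time variable. Let $0<s<1$. From $h_y=v-u$ and (\ref{oneside}) we deduce
\begin{align*}
h(y+s)+h(y-s)-2h(y)&=\int_y^{y+s}v-\int_{y-s}^yv-\int_{y-s}^y\big(u(\xi+s)-u(\xi)\big)\,d\xi\\
&\ge-\int_{y-1}^{y+1}|v|-\frac52 .
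\end{align*}
We integrate over $s\in(0,1)$ and use (\ref{uloc}):
$$
2h(y)\le\int_{y-1}^{y+1}(h+|v|)+\frac52\le C .
$$
It follows that $\int_y^{y+1}u=\int_y^{y+1}v-h(y+1)+h(y)$ is bounded in absolute value by $C$. By (\ref{oneside}) again,
$$
\int_y^{y+1}u-\frac52\le u(y)\le\int_{y-1}^yu+\frac52 ,
$$
and so $|u|\le C$. Finally, as in \cite{H1,H2}, the damped equation $v_t=h(u-v)$ transfers this bound to the effective velocity:
$$
|v|\le\max(\|v_0\|_{L^\infty},C).
$$
Together with (\ref{uloc}), this proves all the estimates of the theorem on $[0,T^*)$.

\subsection*{Global existence}
We return to the variable $x$. We now know that $|\p_x\ln h|=|v-u|\le C_1$, where $C_1$ depends only on $\|v_0\|_{L^\infty}$. Since $|u|\le C$, the interval with centre $x$ and radius $1+Ct$ contains at time $t$ a mass at least $2\inf h_0$. Therefore
$$
h(t,x)\ge\frac{\inf h_0}{1+Ct}\,e^{-C_1(1+Ct)} .
$$
To bound the derivatives we write the system as
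$$
\p_tu-\p_x^2u=(v-2u)\,\p_xu-h(v-u),\qquad\p_xh=h(v-u),\qquad\p_tv+u\,\p_xv=h(u-v).
$$
Suppose that $T^*<\infty$ and that $(h,u,v)$ is bounded in $C^k(\R)$ on $[0,T^*)$. We know this for $k=0$. Duhamel's formula for the first equation gives
$$
\|\p_x^{k+1}u(t)\|_{L^\infty}\le\|\p_x^{k+1}u_0\|_{L^\infty}+C_k\int_0^t\frac{1+\|\p_x^{k+1}u(s)\|_{L^\infty}}{\sqrt{t-s}}\,ds .
$$
By Gronwall's lemma, $u$ is bounded in $C^{k+1}$. The second equation then bounds $h$ in $C^{k+1}$, and the third bounds $v$ in $C^{k+1}$. By induction all these norms stay bounded, which contradicts the maximality of $T^*$. Thus $T^*=\infty$. \hfill$\Box$

\section{Proof of Theorem \ref{thlimit}}
\label{s5}
By Theorem \ref{thbound}, the functions $h^\nu$, $u^\nu$ and $v^\nu$ are bounded on $(0,\infty)\times\R$, uniformly in $\nu$. We drop the index $\nu$ when no confusion is possible.

\subsection*{Local dissipation estimates}
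Let $\varphi\in C_c^\infty(\R)$ and $T>0$. We multiply (\ref{energy}) by $\varphi^2$ and integrate. The viscous flux produces the term $-2\nu\iint\varphi\varphi'hu\,\p_xu$, which is absorbed by Young's inequality. Using only the bounds on $h$ and $u$, we get
\begin{equation}
\nu\int_0^T\!\!\int_\R\varphi^2h(\p_xu)^2\,dx\,dt\le C_{\varphi,T}\,(1+\nu).
\label{diss1}
\end{equation}
In the same way, (\ref{BDent}) and the bound on $v$ give
\begin{equation}
\nu\int_0^T\!\!\int_\R\varphi^2(\p_xh)^2\,dx\,dt\le C_{\varphi,T}.
\label{diss2}
\end{equation}
In particular $\nu h\p_xu$ and $\nu\p_xh$ tend to $0$ in $L^2_{loc}([0,\infty)\times\R)$.

\subsection*{Compactness and passage to the limit}
We follow the usual argument (see \cite{DP,CP1}). Let $\psi\in C^2(\R)$. The derivative of $\eta^\psi$ with respect to the momentum $hu$ is
$$
\Theta(h,u)=\int_{-1}^1\psi'(u+2s\sqrt h)\sqrt{1-s^2}\,ds .
$$
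On the range of our solutions, $\Theta$, $\Theta_u$ and $\sqrt h\,\Theta_h$ are bounded. From (\ref{SW}) we obtain
$$
\p_t\eta^\psi+\p_xq^\psi=\p_x(\nu\,\Theta\,h\,\p_xu)-\nu\,\Theta_u\,h(\p_xu)^2-\nu\,\Theta_h\,h\,\p_xu\,\p_xh .
$$
The first term on the right tends to $0$ in $H^{-1}_{loc}$. The other two are bounded in $L^1_{loc}$ by (\ref{diss1}) and (\ref{diss2}). The left hand side is bounded in $W^{-1,\infty}$. By Murat's lemma \cite{Murat} it is relatively compact in $H^{-1}_{loc}$.

Theorem \ref{thLPS} now gives a subsequence along which $(h^\nu,h^\nu u^\nu)\to(h,m)$ almost everywhere, with $|m|\le Ch$. We set $u=m/h$ on $\{h>0\}$ and $u=0$ elsewhere. If $f$ is continuous, then $hf(m/h)$ is a continuous function of $(h,m)$ on $\{|m|\le Ch\}$. Hence
\begin{equation}
h^\nu f(u^\nu)\to hf(u)\quad\mbox{boundedly and almost everywhere.}
\label{conv}
\end{equation}
We can therefore pass to the limit in the weak forms of (\ref{SW}) and (\ref{energy}). This gives (\ref{SV}), with the initial datum $(h_0,u_0)$, and (\ref{enineq}).

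\subsection*{Sharp bounds on the Riemann invariants}
Assume the additional hypotheses. Let $a'<a$ and $\e=(a-a')/4$. We set
$$
c_0=\tfrac12(u_0^\nu-a'),\qquad d_0=v_0^\nu-u_0^\nu .
$$
For small $\nu$ we have $c_0\ge\sqrt{h_0^\nu}+\e$. By (\ref{prep}), uniformly in $x$,
$$
\frac{\nu\,c_0^2\,\p_xc_0}{h_0^\nu}+Q(h_0^\nu,v_0^\nu-a',c_0)=\frac{\nu\,c_0^2\,\p_xu_0^\nu}{2h_0^\nu}+h_0^\nu-c_0^2-c_0d_0+d_0^2\le-\e^2+o(1).
$$
Thus the datum belongs to $\mathcal R_\nu^-(a')$ when $\nu$ is small.

Theorem \ref{thinv} and (\ref{infQ}) then provide uniformly bounded functions $c^\nu$ such that
$$
h^\nu\Big(h^\nu-\tfrac14(v^\nu-a')_+^2\Big)\le-\tfrac\nu3\,\p_x\big((c^\nu)^3\big).
$$
The right hand side tends to $0$ in the sense of distributions. On the left, replacing $v^\nu$ by $u^\nu$ costs at most $Ch^\nu|v^\nu-u^\nu|=C\nu|\p_xh^\nu|$, which tends to $0$ in $L^2_{loc}$. By (\ref{conv}) we conclude that
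$$
4h^2\le h\,(u-a')_+^2\quad\mbox{almost everywhere.}
$$
On $\{h>0\}$ this says that $u-2\sqrt h\ge a'$. We let $a'\uparrow a$. The inequality $u+2\sqrt h\le b$ follows by reflection. \hfill$\Box$

\section{Proof of Theorem \ref{thdry}}
\label{s6}
\subsection*{Approximate solutions and compactness}
Let $j_\e$ be a standard mollifier supported in $[-\e,\e]$, with $0<\e\le1$. We take the smooth data
$$
h_0^\e=\big(j_\e*\sqrt{h_0}+\e\big)^2,\qquad u_0^\e=j_\e*u_0 .
$$
If $\int_Ih_0^\e\,dx=\nu M$, then
$$
\int_Ih_0^\e(v_0^\e)^2dx\le2\nu M\|u_0\|_{L^\infty}^2+8\nu^2\|\p_x\sqrt{h_0}\|_{L^2}^2 .
$$
So (\ref{hyp}) holds with some $M$ that is independent of $\e$. Let $A=C_0M$. By Theorem \ref{thbound}, the solutions satisfy $\sqrt{h^\e}+|u^\e|\le A$, and
$$
2\nu\,\p_x\sqrt{h^\e}=\sqrt{h^\e}\,(v^\e-u^\e)\quad\mbox{is bounded in }L^\infty(0,\infty;L^2_{loc}).
$$

We pass to the limit as in Mellet and Vasseur \cite{MV}; the bound on $u^\e$ makes the argument short. By (\ref{diss1}), the $x$-derivatives of $h^\e$ and $h^\e u^\e$ are bounded in $L^2_{loc}$. By (\ref{SW}), their time derivatives are bounded in $L^2_{loc}(H^{-1}_{loc})$. The Aubin--Lions lemma gives a subsequence along which $h^\e\to h$ locally uniformly and $h^\e u^\e\to hu$ almost everywhere. Then $\sqrt{h^\e}u^\e\to\sqrt h\,u$ in $L^2_{loc}$, while $\p_x\sqrt{h^\e}\rightharpoonup\p_x\sqrt h$ weakly. Since
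$$
u\,hv=hu^2+2\nu\,\sqrt h\,u\,\p_x\sqrt h,
$$
the limit satisfies (\ref{weak}).

Let $J$ be a bounded interval disjoint from $[x_1-\e-At,\,x_2+\e+At]$. The particles that lie in $J$ at time $t$ come from an interval of length at most $|J|+2At$ on which $h_0^\e=\e^2$. Hence
$$
\int_Jh^\e(t)\,dx\le\e^2(|J|+2At).
$$
Letting $\e\to0$ gives the stated inclusion for the support.

\subsection*{Lower bound on the spreading}
We use an interaction functional of a standard type (compare \cite{PV}). Let $m=\int h_0\,dx$ and $Y=\int_{-\infty}^xh\,dx'$. The function $Y$ is Lipschitz, with $\p_xY=h$ and $\p_tY=-hu$. Set
$$
Z(t)=\int_\R Y(m-Y)\,dx,\qquad B(t)=\int_\R(2Y-m)\,hv\,dx .
$$
Locally in time, $hv$ is bounded in $L^2$ and has compact support. We may therefore test the second equation of (\ref{weak}) with $2Y-m$. The two terms containing $v$ cancel, and we find
\begin{equation}
B'=\int_\R h^3dx,\qquad Z'=\int_\R(2Y-m)\,hu\,dx=B+2\nu\int_\R h^2dx .
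\label{BZ}
\end{equation}

Suppose that $B\le0$ at all times. Then $\int_0^\infty\!\int h^3dx\,dt<\infty$. By (\ref{BZ}) we also have $Z'\le2\nu\sqrt m\,(\int h^3dx)^{1/2}$, so that $Z\le C\sqrt{1+t}$. On the other hand, H\"older's inequality gives
$$
\int_0^m\big(s(m-s)\big)^{2/3}ds=\int_\R\big(Y(m-Y)\big)^{2/3}h\,dx\le Z^{2/3}\Big(\int_\R h^3dx\Big)^{1/3}.
$$
Hence $\int h^3dx\ge C^{-1}(1+t)^{-1}$, which is not integrable in time. This is a contradiction.

Thus $B(t_1)>0$ for some $t_1$. By (\ref{BZ}), $Z'\ge B(t_1)$ for $t\ge t_1$. Since $Z(t)\le\frac{m^2}4\,{\rm diam}\,{\rm supp}\,h(t)$, the proof is complete. \hfill$\Box$

\section*{Appendix}
We prove Lemma \ref{lemK}. Under the substitution $(h,u,v,c)\mapsto(k^2h,ku,kv,kc)$, the functions $Q$, $G$ and $K$ are multiplied by $k^2$, $k^5$ and $k^4$ respectively. We may therefore assume that $c=1$.

Write $v=2+\zeta$ and $u=2+\zeta-d$. From (\ref{defQ}) and (\ref{ode}) we get
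\begin{align*}
Q&=h-1-\zeta+\zeta^2,&Q_c&=-5\zeta,\\
G&=h^2\Big(\zeta-d-\tfrac12+\tfrac43\sqrt h-\tfrac56h^2\Big),&G_c&=\tfrac52h^2(h^2-1).
\end{align*}
Let $P=\frac23(h^{3/2}-1)=\int_1^h\sqrt s\,ds$. Substitution in (\ref{defK}) gives
$$
K=-2hd^2+5h^{3/2}d\,(\sqrt h\,\zeta-P)-5h^2\Big[\tfrac12(h^2+1)\zeta^2-2\sqrt h\,P\zeta+\tfrac12(h^2-1)(h-1)\Big].
$$
Since $\frac12(h^2+1)=h+\frac12(h-1)^2$, the bracket equals
$$
(\sqrt h\,\zeta-P)^2+\tfrac12(h-1)^2\zeta^2+S,
$$
where
$$
S=\int_1^hds\int_1^hs\,ds-\Big(\int_1^h\sqrt s\,ds\Big)^2 .
$$
By the Cauchy--Schwarz inequality, $S\ge0$, both for $h\ge1$ and for $h\le1$. With $R=\sqrt h\,(\sqrt h\,\zeta-P)$ we conclude that
$$
K=-2h\Big(d-\frac54R\Big)^2-\frac{15}8\,hR^2-\frac52\,h^2(h-1)^2\zeta^2-5h^2S\le0 .
$$
\hfill$\Box$

\end{document}
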